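\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Mink}{\mathbb{L}}
\newcommand{\bl}{\mathfrak{b}}
\newcommand{\hd}{\mathfrak{h}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Erank}{\operatorname{Rank}}
\newcommand{\divGMT}{\widehat{\operatorname{div}}}

\begin{document}

\title[Flats without flat tori]{A closed smooth manifold of non-positive curvature with flats but no flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed $C^\infty$ Riemannian manifold of non-positive sectional curvature whose universal cover has Euclidean rank two and whose fundamental group does not contain $\Z^2$. This gives a negative answer to the flat closing problem for Riemannian manifolds and shows that the closing theorem of Bangert and Schroeder does not extend from real analytic to smooth metrics. Thus the Euclidean rank of a cocompact Hadamard manifold, which is detected by filling invariants at infinity, is not detected by abelian subgroups.
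\end{abstract}

\keywords{Hadamard manifolds, Euclidean rank, flat closing problem, filling invariants, aperiodic tilings}
\maketitle

\section{Introduction and statement of the main results}

The Euclidean rank $\Erank X$ of a Hadamard manifold $X$ is the largest dimension of a flat in $X$. If $X$ covers a closed manifold $M$ then, by a theorem of Anderson and Schroeder \cite{AS}, the rank depends only on the quasi-isometry class of $\pi_1(M)$. Following work of Brady and Farb \cite{BF}, Wenger \cite{W} showed how to read it off from filling invariants at infinity: in a proper cocompact Hadamard space the homological divergence $\divGMT_k$ grows at least like $r^{k+2}$ for $k=\Erank X-1$ and at most like $r^{k+1}$ for $k\geq\Erank X$. For recent work on the isoperimetric counterpart see \cite{P,St}.

An older problem asks whether the rank is also visible in the algebra of $\pi_1(M)$. By the flat torus theorem a subgroup $\Z^k$ produces a $k$-flat. The \emph{flat closing problem} asks for the converse. For smooth manifolds it appears in Yau's list \cite[Problem 65]{Y}, and Gromov \cite[6.B$_3$]{G} raised it for singular spaces. Bangert and Schroeder \cite{BS} proved the converse for real analytic metrics. For smooth metrics it is known for flats of codimension one \cite{Sch}. Martelli \cite{Ma} recently found a compact locally ${\rm CAT}(0)$-space for which it fails. His example is a flat cone space which is not a manifold, so it leaves the Riemannian problem open. Our main result settles this problem.

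\begin{thm}\label{main}
There exists a closed $C^\infty$ Riemannian manifold $M$ of non-positive sectional curvature such that $\Erank\widetilde M=2$ and $\pi_1(M)$ has no subgroup isomorphic to $\Z^2$.
\end{thm}

In particular $\pi_1(M)$ is not hyperbolic, although $M$ contains no immersed totally geodesic flat torus. Taking powers of $M$ and applying \cite[Theorem 1.3]{W}, \cite{AS} and \cite{BS} we obtain the following.

\begin{cor}
For every $n\geq1$ there is a closed smooth manifold $M_n$ of non-positive curvature with $\Erank\widetilde M_n=2n$, and hence $\divGMT_{2n-1}(\widetilde M_n)\succeq r^{2n+1}$, such that every abelian subgroup of $\pi_1(M_n)$ has rank at most $n$. No closed manifold with this fundamental group has a real analytic metric of non-positive curvature.
\end{cor}

Almost all of the work goes into the next theorem, whose proof uses only standard facts. We pass from it to a closed manifold by Ontaneda's Riemannian hyperbolization \cite{O}.

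\begin{thm}\label{convex}
There exists a compact $C^\infty$ Riemannian manifold of non-positive curvature with strictly convex boundary whose universal cover contains a flat plane and which contains no immersed totally geodesic flat torus.
\end{thm}

Here is the idea. We construct finite square complexes $X_j$ with side length $L_j=8^j$. The complex $X_j$ is essentially a subdivision of $X_{j+1}$ in which different sheets have been identified over certain squares, called holes. Each $X_j$ can be thickened to a manifold which is locally isometric to a product $\Hyp\times\Hyp$ of hyperbolic spaces up to an error $e^{-L_j^2}$. A conformal change of size about $e^{-CjL_j}$ creates negative curvature between the sheets. It absorbs the error everywhere except on a thickening of $X_{j+1}$, and there the error can be reduced to $e^{-L_{j+1}^2}$. The process converges in $C^\infty$, and flats survive only on a set which contains no closed geodesic.

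Approaching flat closing through aperiodic tilings goes back to Gromov \cite{G} and to Kari and Papasoglu \cite{KP}. Our complexes borrow the idea of a tile set which simulates another one from Durand, Romashchenko and Shen \cite{DRS}; compare also Mozes \cite{Mo}. Our conformal factors are plurisubharmonic with respect to the flat planes of $\Hyp\times\Hyp$ in the sense of Harvey and Lawson \cite{HL}. The dimension of the example is very large and we make no attempt to reduce it.

Section~\ref{prelim} collects the facts we use. In Section~\ref{proof} we deduce both theorems from Proposition~\ref{key}. The remaining sections prove this proposition: Section~\ref{complexes} constructs the complexes, Section~\ref{charts} their charts, and Section~\ref{barriers} the conformal factors.

\section{Preliminaries}\label{prelim}

\subsection{Flats and square complexes}
Let $Y$ be a compact non-positively curved space. If $\pi_1(Y)$ is not hyperbolic then $\widetilde Y$ contains a flat plane, and if $\pi_1(Y)$ contains $\Z^2$ then $Y$ contains an immersed totally geodesic flat torus \cite[III.H.1.5, II.7.1]{BH}.

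Our square complexes have horizontal and vertical edges. Such a complex $X$ is non-positively curved if no two squares have the same pair of edges at a corner. Then $\widetilde X$ embeds in the product $T_1\times T_2$ of the two trees dual to its hyperplanes. We write $d_1,d_2$ for the horizontal and vertical distances, measured in these trees. Balls refer to $\max\{d_1,d_2\}$. A \emph{box} is a set $\widetilde X\cap(I\times J)$ with $I\subset T_1$ and $J\subset T_2$ connected. Disconnected complexes are treated componentwise.

\subsection{The model space}
Let $\Hyp$ be the hyperboloid in a Minkowski space $\Mink$. A \emph{linear function} on $\Hyp$ is a function $\ell=\langle\cdot,n\rangle$ with $n\in\Mink$. It satisfies $\Hess\ell=\ell\,g_\Hyp$. The functions $\cosh d(\cdot,o)$ are linear.

A tangent plane $\Pi$ of $\Hyp\times\Hyp$ is \emph{mixed} if it is spanned by one vector from each factor. The sectional curvature $K(\Pi)$ is non-positive, and $|K(\Pi)|$ is comparable to the squared distance from $\Pi$ to the set of mixed planes. We write $\Delta_\Pi f=\tr(\Hess f|_\Pi)$. If $\varphi,\psi>0$ satisfy $\Hess\varphi\geq a\varphi\, g_\Hyp$ and $\Hess\psi\geq b\psi\, g_\Hyp$, then $G(p,q)=\varphi(p)\psi(q)$ satisfies
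\begin{equation}\label{product}
 \Delta_\Pi G\geq(a+b)G\qquad\text{for all mixed }\Pi.
\end{equation}
On any Riemannian manifold the curvature $\widehat K$ of $e^{2f}g$ is given by
\begin{equation}\label{conformal}
 e^{2f}\widehat K(\Pi)=K(\Pi)-\Delta_\Pi f-|df|^2+\big|df|_\Pi\big|^2\leq K(\Pi)-\Delta_\Pi f.
\end{equation}

\subsection{Closing up}
The following statement is established by Ontaneda in the proof of \cite[Theorem A]{O}, by hyperbolizing a manifold with one singular point whose link is $B$. In that theorem $B$ is almost flat, but this is used only to verify the hypothesis on the Whitehead group and to attach a cusp to $V$.

\begin{thm}[Ontaneda]\label{ontaneda}
Let $(B,h)$ be a closed connected Riemannian manifold which bounds a compact smooth manifold and satisfies $\operatorname{Wh}(\pi_1B)=0$. Then for arbitrarily large $t_0$ there is a compact negatively curved manifold $V$ with $\partial V=B$ whose metric on a collar $[t_0,t_0+1]\times B$ of $\partial V=\{t_0\}\times B$ is $dt^2+e^{2t}h$.
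\end{thm}

A metric $u^{-2}\bar g$ on the interior $W$ of a compact manifold is \emph{conformally compact} if $\bar g$ and $u$ are smooth up to the boundary, $u>0$ on $W$, and $u=0$, $du\neq0$ on the boundary. Its curvature is $-|du|^2+u\Delta_\Pi u+u^2\bar K(\Pi)$. For small $\delta$ the curvature is therefore negative outside $W_\delta=\{u\geq\delta\}$, and $W_\delta$ has strictly convex boundary.

\begin{lem}\label{closing}
Let $W$ be connected, conformally compact and non-positively curved. For small $\delta$ there is a closed non-positively curved manifold $M$ which contains $W_\delta$ as a totally geodesic submanifold and in which every plane of curvature zero is tangent to $W_\delta$.
\end{lem}

\begin{proof}
In a collar of the boundary replace $\bar g$ by $(1-\tau)\bar g+\tau(du^2+h)$, where $\tau$ passes from $0$ to $1$ as $\varepsilon\log u$ passes from $-1$ to $-2$. Since $u\,\partial_u\tau$ and $u^2\partial_u^2\tau$ are $O(\varepsilon)$, the curvature stays negative there for small $\varepsilon$. The end now has the form $dt^2+e^{2t}h$.

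Next consider the warped product $\Hyp^3\times_{\cosh r}W$, where $(r,\theta)$ are polar coordinates. It is non-positively curved, and its planes of curvature zero are tangent to the totally geodesic slice $r=0$. In terms of $v=u/\cosh r$ and $z=u\tanh(r)\theta\in\R^3$ its metric is $v^{-2}(\bar g-du^2+dv^2+|dz|^2)$. So it is conformally compact, with boundary $B=\partial(\overline W\times D^3)$. The group $\pi_1B=\pi_1W_\delta$ is a torsion-free ${\rm CAT}(0)$ group, hence $\operatorname{Wh}(\pi_1B)=0$ by \cite{BL}. Normalize the new end as before and replace its part $t\geq t_0$ by the manifold $V$ of Theorem~\ref{ontaneda}.
\end{proof}

\section{Proof of the main result}\label{proof}

Put $L_j=8^j$. The construction runs over \emph{levels} $j\geq j_0$, where $j_0$ is large. The constants $c,C,C_k$ are independent of $j$ and $j_0$, and $o(1)$ refers to $j_0\to\infty$. A function, map or tensor is \emph{tame} at level $j$ if for every $k\geq0$ its $k$-th derivatives are bounded by $e^{C_kL_j}$. It is \emph{negligible} at level $j$ if they are bounded by $e^{C_kL_j-L_j^2}$. Derivatives refer to the metric $g_{j_0}$ below, and maps to $\Hyp\times\Hyp$ are viewed as vector valued. A \emph{barrier of level $j$} is a tame function $\rho$ which satisfies, with respect to $g_j$,
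\begin{equation}\label{barrier}
 \Delta_\Pi\rho\geq e^{-L_j}-e^{CL_j}|K(\Pi)|\qquad\text{for all planes $\Pi$ over }\{\rho\geq0\}.
\end{equation}
Set $j(0)=j_0$ and $j(n)=j_0+\lfloor(n-1)/7\rfloor$ for $n\geq1$, and let $n(j)$ be the least $n$ with $j(n)=j$.

\begin{prop}\label{key}
For all large $j_0$ there are a manifold $Z_0$, smooth functions $\rho_n\colon Z_n\to\R$ with $Z_{n+1}=\{\rho_n<4\}$, and Riemannian metrics $g_j$ on $Z_{n(j)}$ with the following properties.
\begin{enumerate}
\item Every point of $Z_{n(j)}$, and every closed curve in $Z_{n(j)}$ of length at most $L_j/10$, has a neighborhood with a tame local diffeomorphism to $\Hyp\times\Hyp$ whose induced metric differs negligibly from $g_j$. Moreover, $g_{j+1}-g_j$ is negligible at level $j$.
\item For $n\geq1$ the function $\rho_n$ is a barrier of level $j(n)$.
\item The set $\{\rho_0\leq5\}$ is compact. At each point of $\{0\leq\rho_0\leq5\}$ we have $\Delta_\Pi\rho_0\geq c$ whenever $|K(\Pi)|\leq c$. Moreover, at each such point either $K(\Pi)\leq0\leq\Delta_\Pi\rho_0$ for all $\Pi$, or $|d\rho_0|\geq c$ and $\Delta_\Pi\rho_0\geq-o(1)$ for all $\Pi$.
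\item For each $t\in(4,5)$ some component of $\{\rho_0<t\}$ has non-hyperbolic fundamental group.
\end{enumerate}
\end{prop}

For the rest of the paper fix a smooth convex function $\chi$ which vanishes exactly on $(-\infty,0]$ and has slope $1$ on $[1,\infty)$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{convex}]
Let $\zeta\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. For $n\geq1$ the function $\zeta_n=\prod_{i<n}\zeta(\rho_i)$ is tame at level $j(n)$ and has compact support in $Z_n$. Choose a regular value $t\in(4,5)$ of $\rho_0$, let $W$ be a component as in (4), and set $u=1-\chi(\rho_0)/\chi(t)$. For a large constant $A$ put $\omega_n=\exp(-AnL_{j(n)})$, and define on $W$
\[
 g=g_{j_0}+\sum_{j\geq j_0}\zeta_{n(j+1)}(g_{j+1}-g_j),\qquad
 f=-\log u+\sum_{n\geq1}\omega_n\zeta_n\chi(\rho_n).
\]
Both series converge in every $C^k$ norm, since $\sum_j e^{C_kL_j-L_j^2}$ and $\sum_n e^{(C_k-An)L_{j(n)}}$ are finite. Hence $\widehat g=e^{2f}g$ is a smooth conformally compact metric. We estimate its curvature $\widehat K$ at a point $z$.

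Suppose first that $\rho_0(z)>3$. Near $z$ we have $g=g_{j_0}$ and $f=h(\rho_0)$, where $h''\geq h'^2$ and $h'\geq c$. By \eqref{conformal},
\[
 e^{2f}\widehat K(\Pi)\leq K(\Pi)-h'\Delta_\Pi\rho_0-h'^2|d\rho_0|^2 .
\]
By (1) we have $K\leq o(1)$, so by (3) the right side is negative if $|K(\Pi)|\leq c$. If $K(\Pi)<-c$ it is negative in both alternatives of (3), because $o(1)h'-c^2h'^2\leq o(1)$.

Now let $\rho_0(z)\leq3$, and let $m\leq\infty$ be the least index with $\rho_m(z)>2$. For $n\leq m$ the function $\zeta_n-1$ vanishes to infinite order at $z$, and the $2$-jet of $g-g_{j(n)}$ at $z$ is negligible at level $j(n)$. So \eqref{barrier} and (3) persist for $g$ with slightly worse constants. Denoting by $f_n$ the $n$-th term of $f$, with $f_0=-\log u$, we get for large $A$ and $j_0$
\begin{equation}\label{terms}
 \Delta_\Pi f_n\geq\tfrac12\,\omega_n\chi'(\rho_n)e^{-L_{j(n)}}-2^{-n-2}|K(\Pi)|,\qquad n\leq m,
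\end{equation}
where $\Delta_\Pi$ and $K$ refer to $g$. If $m<\infty$, write $L=L_{j(m)}$. The terms with $n>m$ have total $C^2$ norm at most $\omega_me^{-3L}$, and $K\leq e^{CL-L^2}$ by (1). Therefore
\[
 e^{2f}\widehat K(\Pi)\leq2e^{CL-L^2}-\tfrac14\,\omega_me^{-L}<0,
\]
since $\omega_m\geq e^{-7Aj(m)L}$ and $L=8^{j(m)}$. If $m=\infty$ then, by (1), the curvature tensor of $g$ at $z$ is that of $\Hyp\times\Hyp$. So \eqref{terms} gives $\widehat K(\Pi)\leq0$, with equality only if $K(\Pi)=0$ and $z$ lies in
\[
 Z_\infty=\{\rho_n\leq0\text{ for all }n\}.
\]

Thus $\widehat g$ has non-positive curvature, all flats lie in $Z_\infty$, and there is no $3$-flat. By (4) the universal cover of $W_\delta$ contains a flat plane. Suppose $Z_\infty$ contains a closed $\widehat g$-geodesic. Since $df=0$ on $Z_\infty$, it is a $g$-geodesic. Letting $j\to\infty$ in (1) we obtain closed curves in $\Hyp\times\Hyp$ of bounded length whose geodesic curvature tends to zero. This is impossible in a Hadamard manifold. So $W$ contains no flat torus, and Theorem~\ref{convex} follows. Theorem~\ref{main} now follows from Lemma~\ref{closing} and the flat torus theorem.
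\end{proof}

\section{A hierarchy of square complexes}\label{complexes}

A square of $X_j$ will consist of a position in a planar pattern of instructions and the contents of a finite memory. The instructions say how the contents of adjacent squares are related.

\subsection{Layouts}
Fix a set $\mathcal A$ of \emph{addresses}, divided into $16$ ordered classes of $73$ elements which are indexed by $(2\Z/8\Z)^2$. A \emph{signature} is a $3\times3$ array of addresses. A \emph{layout} assigns to each unit edge of the grid $\Z^2$ an \emph{instruction} of one of the four kinds
\[
 {\rm blank},\qquad {\rm wall}(\varsigma,\varsigma'),\qquad
 {\rm gate}(c^-,c^+;\varsigma,\varsigma'),\qquad{\rm gate}(c^-,c^+;*,\varsigma'),
\]
where $\varsigma,\varsigma'$ are signatures and $c^\pm\in\{0,1,2\}$. Gates of the last kind are called \emph{fresh}. All edges of a grid line must be of the same kind. The \emph{cut} of a line is $0$ if it consists of fresh gates, $2$ if it consists of walls, and $1$ otherwise.

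From a layout $\mathcal L$ we construct a layout $\sigma\mathcal L$. Scale $\mathcal L$ by $8$ and call its lines, edges and vertices \emph{old}. The new \emph{holes} are the closed $2\times2$ squares centered at the points of $2\Z^2$. To a new hole $R$ assign the first address $a(R)$ in the class of its center which does not occur in the instruction of an old edge within $\ell^\infty$-distance $2$ of the center. There are at most four such edges, with at most $18$ addresses each. The signature of $R$ lists the addresses of $R$ and of its eight neighbors. An edge $e$ on the horizontal or vertical line with coordinate $n$ receives the following instruction, where congruences are modulo $8$.
\begin{itemize}
\item $n$ odd: a wall with the signatures of the two holes containing $e$.
\item $n\equiv\pm2$: blank.
\item $n\equiv4$: a fresh gate with the signature of the hole containing $e$, where $c^\pm$ is the cut of the old line $n\pm4$.
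\item $n\equiv0$: the instruction of the old edge, with $*$ replaced by the signature of the hole containing $e$.
\end{itemize}

We only use the layouts $\sigma^k\mathcal L_0$, where $\mathcal L_0$ is blank everywhere. Each signature in them \emph{names} a hole created at some step. When we use such a layout at level $j$, the holes created in the last step have level $j$, those of the previous step level $j+1$, and so on. Two distinct holes \emph{touch} if they have the same level and meet, or if the boundary of the one of higher level meets the other.

An old edge which meets a new hole contains its center. The choice of addresses therefore shows that \emph{holes of different levels which touch, or which are named on edges with a common vertex, have disjoint signatures}. If several holes of one level have a common point, then they and their neighbors lie in a $4\times4$ array of holes and so have distinct addresses.

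A \emph{block} is the restriction to $[-12,12]^2$ of a translate of some $\sigma^k\mathcal L_0$. There are finitely many blocks. A block $\bl$ determines $\sigma^i\bl$ on $8^i[-11,11]^2$. A \emph{header} is a pair $\hd=(\kappa,\bl)$ with $\kappa\in\{-128,\dots,128\}^2$ and $\bl$ a block. We let $\beta(\hd)$ be the block seen in $\sigma^2\bl$ around the point $\kappa$. Fix a finite field $\F$ and identify the set of headers with a subset of $\F$.

\subsection{Flows}
A \emph{state} $s$ assigns to each address a \emph{register} in $\F^3$. We write $(s_R,s_R^+,s_R^-)$ for the register at $a(R)$. The \emph{flow} of $R$ is the action of $t\in\F$ given by
\[
 s_R\mapsto s_R+t,\qquad s_R^\pm\mapsto s_R^\pm+t\,s_{R+(\pm2,2)},
\]
where $R+(\pm2,2)$ are the upper diagonal neighbors of $R$. With $R_\pm=R-(\pm2,2)$, the \emph{value} of $R$ in the state $s$ is
\[
 \eta_R(s)=\big(s_R,\;s_R^+,\;s_R^-,\;s^+_{R_+}-s_{R_+}s_R,\;s^-_{R_-}-s_{R_-}s_R\big)\in\F^5 .
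\]
The flow and the value depend only on the signature of $R$.

\begin{lem}\label{flows}
Let $\mathcal R$ be a set of holes of one level with a common point, and let $O$ be an orbit of the group generated by their flows.
\begin{enumerate}
\item For $R\in\mathcal R$ the value $\eta_R$ is invariant under the flows of the other holes of $\mathcal R$. Two flows commute unless the holes are diagonal neighbors.
\item If $\mathcal R'\subset\mathcal R$ contains no diagonal pair, then two states in $O$ lie in the same orbit of the flows of $\mathcal R'$ if and only if they give the same values to all holes of $\mathcal R\setminus\mathcal R'$.
\item Prescribed values are attained simultaneously on $O$ if this holds for each single hole and each diagonal pair. For a diagonal pair $R,R'$ there do not exist two values of $R$ and two values of $R'$ such that all four combinations are attained on $O$.
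\end{enumerate}
\end{lem}

\begin{proof}
Color the holes as a checkerboard. Flows and values of holes of different colors involve disjoint sets of registers, so it suffices to consider a pair $R$, $R'=R+(\pm2,2)$. The invariance of the values is immediate. The commutators of the two flows change only $s_R^\pm$ and are central, so $O$ is parametrized by $(s_R,s_{R'},s_R^\pm)\in\F^3$. The orbits of the flow of $R'$ are the fibers of $(s_R,s_R^\pm)$, hence of $\eta_R$. The orbits of the flow of $R$ are the fibers of $(s_{R'},s_R^\pm-s_Rs_{R'})$, hence of $\eta_{R'}$. Being attained simultaneously is the incidence relation between points and non-vertical lines of $\F^2$.
\end{proof}

\subsection{The complexes}
Let $j\geq1$. A square of $X_j$ is a triple $(\bl,Q,s)$, where $\bl$ is a block, $Q\subset8^{j+2}[-3,3]^2$ is a unit square of the layout $\sigma^{j+2}\bl$, and $s$ is a state. Each vertical side $e$ of $Q$ gets a label according to its instruction. Below, $[s]$ denotes the orbit of $s$ under the flows of the holes named in the instruction. For a gate, $c$ denotes the cut $c^\pm$ on the side of $Q$.
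\begin{itemize}
\item Blank: the label is $(\bl,e,s)$.
\item Wall, where $R$ is the named hole containing $Q$: the label is $(\bl,e,s_R,[s])$.
\item Gate naming $R,R'$ in this order: the label is defined if $s_R=(\kappa,\bl')$ and $s_{R'}=(\kappa',\bl'')$ are headers, $\beta(s_{R'})=\bl'$, and $c\leq\kappa_1<c+64$. It is $(\bl,e,\bl'',\kappa+64\kappa',\kappa'_2,[s])$.
\item Fresh gate naming $R$: the label is defined if $s_R=(\kappa,\bl')$ is a header, $\beta(s_R)=\bl$, and the abscissa $n$ of $e$ satisfies $c\leq8^{-j}n<c+64$. It is $(\bl',e+8^{j+2}\kappa,\kappa_2,[s])$.
\end{itemize}
For horizontal sides exchange the two coordinates. We glue sides with equal labels, leave sides without label free, and give all edges length $L_j$. Crossing a gate amounts to a carry between two digits of a position written in base $64$. Two adjacent squares see the same layout near their common side, so it makes sense to ask which holes contain a given cell, that is, a vertex, edge or square.

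\begin{lem}\label{links}
The states of the squares at a vertex $v$ of $X_j$ lie in one orbit $O(v)$ of the flows of the holes which are named at $v$ or have level $j$ and contain $v$.
\begin{enumerate}
\item Let $\tau$ be a cell at $v$ and $R$ a hole containing $v$ but not $\tau$. Then all squares containing $\tau$ give the same value to $R$. We call it the \emph{known value} $\eta_R(\tau)$.
\item An edge at $v$ is determined by its direction and its known values. The complex $X_j$ is non-positively curved.
\item If $v$ is not a corner of a hole, its link is complete bipartite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal H$ be the set of holes in the statement. For each level occurring in $\mathcal H$, each quadrant at $v$ lies in exactly one hole $R\in\mathcal H$ of this level. Different levels use disjoint registers. So a state in this quadrant amounts to the list of the entries $s_R$ together with an orbit of the flows of these holes. We add $\bl$ and the position of $v$ to the list. Two squares are glued along an edge at $v$ if and only if their states lie in the same orbit of the flows of the holes of $\mathcal H$ containing the edge, and their lists agree or, across a gate, are related by a carry.

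A carry across a vertical line is an injective partial map. It changes only the first coordinates of two consecutive digits, recomputes the block between them, and preserves $\beta$ of the lower header. So it commutes with any carry across a horizontal line and preserves its domain. It follows that all squares at $v$ in a given quadrant have the same list, and that the quadrants which occur form a product set. The edges and squares at $v$ in a given position are thus orbits in $O(v)$ of the flows of the holes containing them.

Now (1) and the first part of (2) follow from Lemma~\ref{flows}. A square is likewise determined by its known values, and each of them is known to one of its two edges at $v$. This gives non-positive curvature. In case (3) all flows commute and each hole of $\mathcal H$ contains at least one of any two perpendicular edges at $v$, so the corresponding orbits intersect.
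\end{proof}

\subsection{Passing to the next level}
We undo the identifications made by the holes of level $j$. Let $X_j^\#$ have squares $(\bl,Q,\hd,s)$ with $\hd\in\F$. Labels are defined as before, with three changes: holes $R$ of level $j$ are ignored in forming $[s]$, the entry $s_R$ is replaced by $\hd$, and $\hd$ is added to the label if no such hole is named. There is a combinatorial map $X_j^\#\to X_j$. It sends $(\bl,Q,\hd,s)$ to $(\bl,Q,s')$, where $R\supset Q$ has level $j$ and $s'$ is the state with $s'_R=\hd$ in the orbit of $s$ under the flow of $R$.

The description of the cells at a vertex given in the last proof applies to $X_j^\#$, with the flows of level $j$ omitted. These flows generate a direct factor of the group acting on $O(v)$, and walls of level $j$ can always be crossed. So Lemma~\ref{flows} gives the following.

\begin{lem}\label{lifts}
A cell of $X_j$ has at most one lift to $X_j^\#$ with prescribed values for the holes of level $j$ containing it. A vertex $v$ has such a lift if and only if the values are attained simultaneously on $O(v)$. The star of this lift maps isomorphically onto the union of those cells at $v$ whose known values of level $j$ agree with the prescribed ones.\qed
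\end{lem}

For a vertex $v$ of a layout of level $j+1$ put $\kappa(v)=\lfloor8^{-j-1}v-c(v)/64\rfloor\in\Z^2$, where $c(v)$ is the pair of cuts of the lines through $v$. Call a square $(\bl,Q,\hd,s)$ \emph{valid} if $\hd$ is a header with $\beta(\hd)=\bl$ and the vertex $v$ of $\sigma^{j+1}\bl$ nearest to $Q$ has $\kappa(v)=0$. If $\hd=(\kappa,\bl')$, we then associate with it the square $(\bl',Q+8^{j+2}\kappa,s)$ of the $8\times8$ subdivision of $X_{j+1}$.

\begin{prop}\label{next}
\begin{enumerate}
\item The valid squares correspond bijectively to those squares of the subdivision whose nearest old vertex $v$ has $|\kappa(v)|_\infty\leq128$. Two valid squares are glued if and only if the corresponding squares are.
\item A component of $X_j^\#$ with an invalid square contains no valid square. Moreover, all of its vertical or all of its horizontal fresh gates are free sides.
\item $\widetilde X_j$ contains arbitrarily large flat squares.
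\end{enumerate}
\end{prop}

\begin{proof}
Consider a line of fresh gates with coordinate $n$ in $\sigma^{j+2}\bl$ and a neighboring old line $n'=n\pm4$ with cut $c$. We claim that
\begin{equation}\label{window}
 c\leq8^{-j}n<c+64\quad\Longleftrightarrow\quad c\leq8^{-j}n'<c+64 .
\end{equation}
This can fail only if $8^{-j}n'\in\{c,c+64\}$. The line $n'$ then comes from a line of $\sigma^2\bl$ which is old if $c=0$, a wall if $c=1$, and blank if $c=2$. In each case its cut is not $c$. This proves the claim. The right side of \eqref{window} says that the corresponding coordinate of $\kappa(v)$ vanishes for $v$ on the line $n'$.

(1) The inverse correspondence is given by $\hd=(\kappa(v),\bl')$ and $\bl=\beta(\hd)$. Across new walls and blank edges, equality of labels means equality of $\bl'$, of the position of the edge in $\sigma^{j+4}\bl'$, and of $s$. The same holds across fresh gates, whose labels are defined by \eqref{window}. On an old edge which is not a fresh gate of $X_{j+1}$, the labels in $X_j^\#$ and in $X_{j+1}$ carry the same information.

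There remains a fresh gate of $X_{j+1}$, say vertical with abscissa $n$. Its cut is $0$, so $\kappa_1=\lfloor8^{-j-1}n\rfloor$, and the two labels are defined simultaneously. With $(\kappa',\bl'')$ the header read by the gate, the position of a small edge $e$ in $\sigma^{j+6}\bl''$ is $e+8^{j+2}(\kappa+64\kappa')$. Conversely, this position and $\bl''$ determine $\kappa+64\kappa'$, which is $\kappa(v)$ for the nearest old vertex $v$ of $\sigma^{j+5}\bl''$. They therefore determine $e$ and $\bl$. So the two labels again carry the same information.

(2) Validity consists of three conditions: one on $\hd$ and one on each coordinate of $\kappa(v)$. Each is preserved across all edges other than fresh gates. By \eqref{window}, the first two hold at a labelled vertical fresh gate, and the third is preserved across it. The same holds with the coordinates exchanged.

(3) Start with a square $(\bl,[0,1]^2,s)$ of $X_k$. If all corners of a square of $X_{i+1}$ have $|\kappa(v)|_\infty\leq128$, then by (1) its subdivision maps to $X_i$. The resulting squares have $Q\subset[-4,66\cdot8^i+4]^2$, so the condition is inherited. We obtain a position preserving map of a square of size $8^{k-j}$ to $X_j$. It is injective on links and hence a local isometry.
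\end{proof}

\section{Charts}\label{charts}

From now on we scale layouts so that holes of level $i$ have side $2L_i$. We write $L=L_j$ and $r=L/1000$. We describe all data for the first factor of $\Hyp\times\Hyp$, using abscissae $x$. The second factor is treated in the same way, using ordinates $y$.

\subsection{Reflections}
Let $\Mink=\R^{1,1}\oplus\R^{\mathcal A}\oplus\R^{\mathcal A\times\F^5}$. The last two summands have orthonormal bases $e_a$ and $f_{a,\eta}$, and $\R^{1,1}$ has null vectors $\xi_\pm$ with $\langle\xi_+,\xi_-\rangle=-\frac12$. Put $\gamma(x)=e^x\xi_++e^{-x}\xi_-$ and $o=\gamma(0)$. For a hole $R$ with horizontal extent $[x_R^-,x_R^+]$ and a small constant $\vartheta>0$, define $\nu_R\in\R^{1,1}$ by
\[
 \langle\gamma(x),\nu_R\rangle=\vartheta\big(e^{x-x_R^+}+e^{x_R^--x}\big).
\]
A change of origin in the plane acts on these vectors by a translation along $\gamma$.

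\begin{lem}\label{vectors}
To every hole $R$ of level $i\geq j_0$ in a layout $\sigma^k\mathcal L_0$ one can assign a unit vector $n_R=\nu_R+\mu_R$ with $\mu_R\in\R^{\mathcal A}$, unchanged by further substitutions, such that the following hold.
\begin{enumerate}
\item Touching holes have orthogonal vectors.
\item $|\mu_R-\mu_R^0|\leq Ce^{-L_i}$, where $\mu_R^0$ depends only on the signature of $R$.
\item Put the origin at a corner $v$ of a square $(\bl,Q,s)$ of $X_j$. If $R$ is named at $v$, or has level $j$ and contains $v$, then $n_R$ is independent of the occurrence of $\bl$ in a layout, up to an error $e^{-L_j^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Order the holes by decreasing level, and within a level by their classes. We look for $\mu_R$ in the span of $e_{a(R)}$ and of the $e_{a(R')}$, where $R'$ runs through the earlier holes touching $R$. There are at most $12$ of these, and their addresses are distinct. The equations are $|\mu_R|^2=1-\langle\nu_R,\nu_R\rangle$ and
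\[
 \langle\mu_R,\mu_{R'}\rangle=-\langle\nu_R,\nu_{R'}\rangle=2\vartheta^2\big(e^{x_{R'}^--x_R^+}+e^{x_R^--x_{R'}^+}\big).
\]
Up to $O(e^{-L_i})$, the right side is $2\vartheta^2$ for holes of the same level in adjacent columns, and $0$ in all other cases, including $R'=R$.

First drop these errors and ignore the other levels. For $\vartheta=0$ the vectors $e_{a(R)}$ form a non-degenerate solution. For small $\vartheta$, sixteen applications of the implicit function theorem give solutions $\mu_R^0$ close to $e_{a(R)}$, with coefficients depending only on the class of $R$. They are supported on the signature of $R$, so they are also orthogonal for touching holes of different levels. The full system is thus a small perturbation of a uniformly non-degenerate one. We solve it hole by hole. Errors in the data are amplified by at most a constant factor per level, which gives (1) and (2) by descending induction.

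For (3), let $\Lambda=L_{2j+2}=64L_j^2$ be the length of the edges of $\bl$. The holes created from $\bl$ by the last $j+2$ substitutions are determined by $\bl$ within distance $8\Lambda$ of $v$. Those on which $n_R$ depends lie within distance $32\sum_{i\leq2j+1}L_i<5\Lambda$. Any other hole $R'$ which enters the equations has a side on a wall of $\bl$. By (2) its signature determines $\mu_{R'}$ up to $Ce^{-\Lambda}$. With the origin at a point of that side, $\nu_{R'}$ is determined up to $Ce^{-\Lambda}$ by the corners of $R'$ within distance $\Lambda$, and these are visible in $\bl$. The total error is at most $C^{j+3}e^{-\Lambda}\leq e^{-L_j^2}$.
\end{proof}

At each vertex $v$ of $X_j$ we fix one choice of these vectors, with the origin at $v$. An occurrence of $\bl'$ yields an occurrence of $\beta(\kappa,\bl')$. So by (3), choices made from adjacent squares, or from corresponding squares of $X_j$ and $X_{j+1}$, differ negligibly.

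Let $J_R(\eta)$ be the reflection of $\Mink$ which exchanges $n_R$ and $f_{a(R),\eta}$. Reflections of touching holes commute. For a cell $\tau$ at $v$ put
\[
 J(\tau,v)=\prod_{v\in R,\ \tau\not\subset R}J_R(\eta_R(\tau)).
\]
To an edge $E$ from $v$ to $v'$ we assign the \emph{transition}
\begin{equation}\label{transition}
 t_{v'v}=J(E,v')\,a_{v'v}\,J(E,v),
\end{equation}
where $a_{v'v}$ is the translation given by the change of origin. If $S$ is a square containing $E$, then $J(S,\cdot)$ differs from $J(E,\cdot)$ at most by the reflection of the hole containing $E$ but not $S$. This reflection is the same at both ends. Hence $t_{v'v}=J(S,v')a_{v'v}J(S,v)$, and the product of the transitions around $S$ is the identity, both up to negligible errors. Composing along shortest edge paths we get transitions $t_{vw}$ for vertices of $\widetilde X_j$ at distance at most $50L$, and they form a cocycle up to negligible errors.

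A point with coordinates $(x,y)$ in a square $S$ at $v$ has the \emph{reference point} $J(S,v)(\gamma(x),\gamma(y))\in\Hyp\times\Hyp$. By means of the transitions we define reference points on the ball of radius $20L$ about $v$. They are well defined up to a bounded distance, because $J_R(\eta)$ moves $\gamma(x)$ by a bounded amount for $x\in[x_R^-,x_R^+]$.

Replace $\mu_R$ by $\mu_R^0$ and discard those terms of $\nu_R$ which come from sides not passing through $v$. This changes $J(\tau,v)$ by $O(e^{-L})$ into an isometry $J^0(\tau,v)$ from a fixed finite set. The \emph{end} of a horizontal edge $E$ at $v$ is the null vector $\xi_E=J^0(E,v)\xi_\pm$, with the sign given by the direction of $E$. The reference points of $E$ stay at bounded distance from the ray from $o$ to $\xi_E$. For a hole $R$ containing $v$ which is named at $v$ or has level $j$, put $\ell_{R,\eta}=\langle\cdot,f_{a(R),\eta}\rangle$. Then
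\begin{equation}\label{ends}
 \ell_{R,\eta}(\xi_E)=\begin{cases}\vartheta&\text{if $E\not\subset R$ and $\eta_R(E)=\eta$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
On the second factor we write $m_{R,\eta}$ for these functions and $\xi_N$ for the ends of vertical edges $N$. By Lemma~\ref{links}, distinct horizontal edges at $v$ have distinct ends. A geodesic of $T_1$ therefore corresponds to a broken geodesic of $\Hyp$ with long sides and angles bounded below. Consequently, \emph{the distances between reference points in the two factors equal $d_1$ and $d_2$ up to an additive constant}.

\subsection{Atlases}
An \emph{atlas of level $j$} on a manifold $Z$ consists of the following.
\begin{itemize}
\item A map $\pi\colon Z\to X_j$, not necessarily continuous, such that each point has a neighborhood whose image has diameter at most $r$.
\item For each vertex $v$, a tame local diffeomorphism $\Phi_v$ into $\Hyp\times\Hyp$, defined near the points which $\pi$ maps to the ball of radius $0.59L$ about $v$. We require that $\Phi_v(z)$ is within distance $r$ of the reference point of $\pi(z)$ in each factor, and that $\Phi_v-t_{vw}\Phi_w$ is negligible.
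\end{itemize}
The map $\pi$ induces a covering $\widetilde Z$ which maps to $\widetilde X_j$. By cutting off the distance from $o$ between $0.52L$ and $0.58L$ in both factors we obtain a partition of unity $\lambda_v$. The \emph{metric of the atlas} is $\sum_v\lambda_v\Phi_v^*g_{\Hyp\times\Hyp}$.

We extend $\Phi_v$ over the ball of radius $20L$ in $\widetilde X_j$ by \emph{averaging}: we replace it by the radial projection of $\sum_w\lambda_wt_{vw}\Phi_w$ to $\Hyp\times\Hyp$. This is a negligible change. In particular, the metric of an atlas has the first property in Proposition~\ref{key}(1). Note that the errors $\Phi_v-t_{vw}\Phi_w$ of the averaged charts are bounded by a tame multiple of the defect of the cocycle, regardless of the errors before averaging.

\subsection{The initial manifold}

\begin{prop}\label{initial}
There are a manifold $Z_0$ with an atlas of level $j_0$ and a tame function $\rho_0$ which satisfy (3) and (4) of Proposition~\ref{key}.
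\end{prop}

\begin{proof}
Let $j=j_0$ and let $r_0$ be a large constant. For a vertex $v$ let $\Omega_v\subset\Hyp\times\Hyp$ be the $r_0$-neighborhood of the reference points of the ball of radius $0.6L$ about $v$. Inside each square, change one of the four transitions by a cut-off so that their composition is exactly the identity near the middle half of the square. This is a negligible change. For corners $v,v'$ of a square, identify a point of $\Omega_v$ with its image whenever the latter lies in $\Omega_{v'}$. The result is a manifold $Z_0$ with an atlas, where $\pi$ assigns a nearest reference point. The first and second derivatives of $\lambda_v$ are $O(1/L)$. Within distance $0.39L$ of $v$ we have $\lambda_v=1$, and the metric is exactly that of $\Hyp\times\Hyp$.

We next define a function $\rho_v$ on $\Hyp\times\Hyp$. For each edge $E$ at $v$ choose a signed distance function $a_E$ from a hyperplane, positive near $\xi_E$ and negative on the convex hull of $o$ and the other ends in the same factor. Write the convex hull of $o$ and the ends of the edges spanning a square with $E$ as $\{b\leq0\text{ for all }b\in\mathcal B_E\}$, where $\mathcal B_E$ is a finite set of signed distance functions. Define $\mathcal B_1,\mathcal B_2$ in the same way from all horizontal and all vertical ends, respectively. Put $a\wedge b=-4\log(e^{-a/4}+e^{-b/4})$ and $\rho_v=\sum_\Theta\chi_0(\Theta)$, where $\Theta$ runs through the functions
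\begin{gather*}
 b(p)\ \ (b\in\mathcal B_1),\qquad b(q)\ \ (b\in\mathcal B_2),\\
 a_E(p)\wedge b(q)\ \ (b\in\mathcal B_E),\qquad a_N(q)\wedge b(p)\ \ (b\in\mathcal B_N).
\end{gather*}
We make the choices so that only finitely many functions occur. All of them are bounded above on the reference points of the star of $v$, say by $t_0-4$ with $t_0\geq4$. We take $\chi_0$ smooth, vanishing on $(-\infty,t_0]$, with $\chi_0''\geq\chi_0'>0$ on $(t_0,\infty)$. Each of the convex hulls lies at bounded distance from the rays to its ends. So every sublevel set of $\rho_v$ lies at bounded distance from the union of the quadrants spanned by the rays to $\xi_E$ and $\xi_N$, where $E$ and $N$ span a square.

We claim that $\Delta_\Pi\chi_0(\Theta)\geq0$ for all $\Pi$, and that $\Delta_\Pi\chi_0(\Theta)\geq c\chi_0'(\Theta)$ for mixed $\Pi$. For a signed distance function $b\geq1$ we have $\Hess b=\tanh b\,(g_\Hyp-db^2)$, which settles the first two types. For $\Theta=a\wedge b\geq1$ we have $d\Theta=\alpha\,da+\alpha'db$ with $\alpha+\alpha'=1$, and
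\[
 \Hess\Theta+d\Theta^2=\alpha\Hess a+\alpha'\Hess b-\tfrac14\alpha\alpha'(da-db)^2+d\Theta^2 .
\]
On the span of $\nabla a$ and $\nabla b$ the two eigenvalues are at least $-\alpha\alpha'/2$ and $3/8$. All others exceed $\frac34\alpha\alpha'$. So the trace on any plane is at least $\alpha\alpha'/4$. If $\alpha\alpha'$ is small, the form is close to one of the first two types. This proves the claim.

Put $\rho_0=\sum_v\lambda_v\rho_v-c_0$. There is a continuous map $X_j\to Z_0$ at bounded distance from the reference points. Choose $c_0>1$ so that its image lies in $\{\rho_0<0\}$, and then $r_0$ so that $\{\rho_0\leq5\}$ is compact. Using $\pi$ we see that the fundamental group of each component of $X_j$ is a retract of that of a component of $\{\rho_0<t\}$. Retracts of hyperbolic groups are hyperbolic, so (4) follows from Proposition~\ref{next}(3).

The $\rho_v$ have bounded $C^2$ norms on $\Omega_v$, hence $\Hess\rho_0=\sum\lambda_v\Hess\rho_v+o(1)$. Where $\rho_0\geq0$, some term $\lambda_v\chi_0(\Theta)$ is bounded below. So the claim gives all of (3), except for the bound $|d\rho_0|\geq c$ at points $z$ at distance at least $0.39L$ from the vertices.

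Suppose that this distance is horizontal, and let $(p_0,q_0)$ be the reference point of $\pi(z)$. Let $Y_1,Y_2$ be the final velocities of the geodesics from $p_0$ to $p$ and from $q_0$ to $q$, parametrized on $[0,1]$. Consider a function $\Theta$ with $\Theta(z)>t_0$. Each signed distance function of $p$ is either at least $0.3L$ or, after increasing $t_0$, at most $t_0-1$ at $p_0$. If $\Theta$ involves one of the second kind, then $Y_1\Theta\geq c$ by convexity and $|Y_2\Theta|\leq C$. Otherwise $\Theta$ is $C^1$-close to a signed distance function of $q$ which is at most $t_0-1$ at $q_0$. Then $Y_2\Theta\geq c$ and $|Y_1\Theta|=o(1)$. So for a large constant $C'$ the derivative of $\rho_0$ along $C'Y_1+Y_2$ is bounded below.
\end{proof}

\section{Separating the sheets}\label{barriers}

\begin{prop}\label{step}
Let $Z$ carry an atlas of level $j$. After replacing $Z$ seven times by a set $\{\rho<4\}$, where $\rho$ is a barrier of level $j$, the remaining set carries an atlas of level $j+1$. The two metrics differ by a tensor which is negligible at level $j$.
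\end{prop}

Proposition~\ref{key} follows from Propositions~\ref{initial} and~\ref{step} by induction. We say that $z\in\widetilde Z$ lies \emph{over} a box if $\pi(z)$ lies in it, and that it is \emph{near} $\partial I$ or $\partial J$ if the projection of $\pi(z)$ to the tree is within $2r$ of this set. In a chart $\Phi_v$ we write $\Phi_v(z)=(p,q)$, and $|x|,|y|$ for the horizontal and vertical distances from $v$ to $\pi(z)$. All barriers come from the following lemma.

\begin{lem}\label{moves}
Consider a box over $I\times J$ in the domain of a chart, tame linear functions $\ell(p)$ and $m(q)$, and an open and closed subset $Y\subset\widetilde Z$.
\begin{enumerate}
\item[(I)] Suppose that $m\leq0$ at the points of $Y$ over the box which are near $\partial J$, and that the points of $\partial I$ are $L/50$-separated. Then there is a barrier $\rho$ such that $m\leq e^{-2L}$ on the part of $Y\cap\{\rho<4\}$ over the box, except within distance $L/100$ of $\partial I$.
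\item[(II)] Suppose that $\min\{\ell,m\}\leq0$ at the points of $Y$ over the box which are near $\partial I$ or $\partial J$. Then there is a barrier $\rho$ such that $\min\{\ell,m\}\leq e^{-2L}$ on the part of $Y\cap\{\rho<4\}$ over the box.
\end{enumerate}
The factors may be exchanged. A single barrier on $Z$ serves for any family of such data which is invariant under deck transformations and has bounded overlap.
\end{lem}

\begin{proof}
In case (II) put $G=\ell_+m_+$. In case (I) put $G=\varphi\, m_+^2$ with
\[
 \varphi(p)=\exp\Big(-\sum_{b\in\partial I}\psi(d(p,p_b))\Big).
\]
Here $p_b$ is the reference point of $b$, and $\psi$ is smooth, convex and non-increasing with $\psi''\leq1$, $\psi=0$ on $[5r,\infty)$ and $\psi(4r)\geq r^2/4$. At most one summand is non-zero, and distance functions are convex. Hence $\Hess\log\varphi\geq-g_\Hyp$, and so $\Hess\varphi\geq-\varphi\,g_\Hyp$. Also $\Hess m^2\geq2m^2g_\Hyp$. In both cases \eqref{product} gives $\Delta_\Pi G\geq G$ on mixed planes where $G>0$.

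Near the boundary of the box we have $G\leq e^{CL-r^2/4}$. Thus $\chi(e^{5L}G-1)$, taken on the part of $Y$ over the box, extends by zero to a smooth tame function. Let $\rho+1$ be the sum of these functions over the family. Where $\rho\geq0$ one summand is bounded below, so $\Delta_\Pi\rho\geq c$ on mixed planes. As $\rho$ is tame and $|K(\Pi)|$ controls the squared distance to the mixed planes up to a negligible error, this implies \eqref{barrier}. Where $\rho<4$ we have $G\leq7e^{-5L}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
In each step we apply Lemma~\ref{moves} to all boxes of the type described and to the analogous boxes with the factors exchanged. We then pass to $\{\rho<4\}$. Except in Step 7 we take $Y=\widetilde Z$.

\smallskip
\emph{Step 1: convex hulls.} Let $v$ be a vertex, and let $m_0$ run through a fixed finite generating set of the cone of linear functions which are non-positive on all vertical ends at $v$. Apply (I) on the ball of radius $0.95L$ to $m=m_0-e^{-0.8L}\cosh d(\cdot,o)$. Near $\partial J$ we have $m_0\leq Ce^r$, so $m<0$. For each horizontal edge $E$ at $v$ do the same with $I=(0.01L,0.95L)\subset E$, using only the ends of the edges which span a square with $E$.

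The distance from a polyhedral cone is controlled by its defining inequalities. Exchanging the factors, we conclude that for $|x|\leq0.35L$ and $|y|\leq0.94L$
\begin{equation}\label{hull}
 p=\sum_E\alpha_E\xi_E+O(e^{-0.44L}),\qquad\alpha_E\geq0 .
\end{equation}
The sum runs over the horizontal edges at $v$. If $|y|\geq0.02L$, it runs only over those which span a square with the vertical edge of the square containing $\pi(z)$. We have $|\langle p,\xi_E\rangle|\geq ce^{-d(p,o)}$, and distinct ends have negative products. Pairing \eqref{hull} with $\xi_E$ therefore gives
\begin{equation}\label{weights}
 \sum_{E'\neq E}\alpha_{E'}\geq e^{-|x|-2r}\ \text{ for all }E,\qquad
 \sum_{E'\neq E_0}\alpha_{E'}\leq e^{-|x|+2r},
\end{equation}
where $E_0$ is the horizontal edge of the square containing $\pi(z)$. The same holds for $q$. Call an edge \emph{heavy} if its coefficient is at least $e^{-0.15L}$. For $|x|\leq0.1L$ there are at least two heavy horizontal edges. If there are exactly two, both have coefficient at least $e^{-0.105L}$.

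From now on all holes have level $j$. We put $\ell_R=\sum_\eta\ell_{R,\eta}$ and $m_R=\sum_\eta m_{R,\eta}$.

\smallskip
\emph{Step 2: corners.} Let $v$ be the common corner of four holes. Let $R,R'$ be two of them, possibly equal, and let $\eta,\eta'$ be values which they do not attain simultaneously on $O(v)$. Apply (II) on the ball of radius $0.3L$ to
\[
 \ell=\ell_{R,\eta}-e^{-0.2L},\qquad m=m_{R',\eta'}-e^{-0.2L}.
\]
To check the hypothesis, suppose both are positive near $\partial I$. By \eqref{ends} and \eqref{weights} we have $\eta_R(E_0)=\eta$. By \eqref{hull} we have $\eta_{R'}(N)=\eta'$ for an edge $N$ spanning a square with $E_0$. The state of this square attains both values, a contradiction. The case of $\partial J$ is symmetric.

Now let $|x|,|y|\leq0.1L$. Any value known to a heavy horizontal edge is attained simultaneously with any value known to a heavy vertical edge. Suppose two heavy horizontal edges have the same direction. They differ in the value of some hole $R$, so no heavy vertical edge knows the value of $R$. Hence all heavy vertical edges lie in $R$ and have the same direction. Two of them differ in the value of a hole $R'$, and by symmetry the heavy horizontal edges lie in $R'$. So $R,R'$ is a diagonal pair, and this contradicts Lemma~\ref{flows}(3).

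There is thus exactly one heavy edge in each of the four directions. These edges give each of the four holes a single value, these values are attained simultaneously, and
\begin{equation}\label{lower}
 \ell_R\geq e^{-0.11L},\qquad m_R\geq e^{-0.11L}.
\end{equation}

In Steps 3 to 6 we fix a vertex $v$ of $\widetilde X_j$ at the center of a hole $R$ and use its chart. By Lemma~\ref{links}(3) the ball of radius $L$ about $v$ is the star of $v$, whose outer vertices are corners of $R$ or midpoints of its sides. The functions $\ell_{R,\eta}$ and $m_{R,\eta}$ are the same in the charts of all these vertices, up to negligible errors, since the reflections of the holes touching $R$ fix $f_{a(R),\eta}$. Put
\[
 T=e^{-L}\cosh d(p,o),\qquad T'=e^{-L}\cosh d(q,o),\qquad\varepsilon=e^{-0.4L}.
\]

\smallskip
\emph{Step 3: outside a hole.} Let $e$ be an edge of $T_1$ leading away from the star of $v$. Consider the box with $I=(0.2L,0.4L)\subset e$ and $J=\{|y|\leq1.3L\}$. The edges over $e$ in this box all know the same value $\eta$ of $R$. For $\eta'\neq\eta$ apply (I) to $m=m_{R,\eta'}-\varepsilon T'/2$. Near $\partial J$ we have $\varepsilon T'\geq e^{-0.11L}$, while $m_{R,\eta'}=O(e^{-0.44L})$ by \eqref{hull} at the nearby corner. We conclude that $m_{R,\eta'}<\varepsilon T'$ over the part $(0.21L,0.39L)$ of $e$.

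\smallskip
\emph{Step 4: matching the factors.} For $\eta\neq\eta'$ apply (II) on the ball of radius $1.3L$ to $\ell=\ell_{R,\eta}-\varepsilon T$ and $m=m_{R,\eta'}-\varepsilon T'$. If $\ell>0$ near $\partial I$, then \eqref{weights} at the nearest vertex shows that the known value of $R$ is $\eta$, so $m<0$ by Step 3. The case of $\partial J$ is symmetric. Hence on this ball
\begin{equation}\label{match}
 \ell_{R,\eta}\leq2\varepsilon T\quad\text{or}\quad m_{R,\eta'}\leq2\varepsilon T'\qquad\text{whenever }\eta\neq\eta'.
\end{equation}

\smallskip
\emph{Step 5: sides.} Let $w$ be a vertex of the star at the midpoint of a vertical side of $R$. Let $I$ be the ball of radius $0.1L$ about its image in $T_1$, and let $J=\{|y|\leq L\}$. Apply (I) to $m=e^{-0.12L}T'-m_R$, which is negative near $\partial J$ by \eqref{lower}.

Consider a point with $|y|\leq0.94L$ within horizontal distance $0.09L$ of $w$. There some $m_{R,\eta'}$ now exceeds $2\varepsilon T'$. By \eqref{match} we have $\ell_{R,\eta}\leq e^{-0.3L}$ for all $\eta\neq\eta'$. So at most one horizontal edge at $w$ outside $R$ is heavy. The same holds for the hole on the other side of $w$. Thus there is exactly one heavy edge in each horizontal direction, and $\ell_R\geq e^{-0.11L}$. By Step 2 this bound also holds for $0.9L\leq|y|\leq1.1L$.

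\smallskip
\emph{Step 6: inside a hole.} Apply (I), with the factors exchanged, to $\ell=e^{-0.12L}T-\ell_R$ on the box $\{|x|\leq L,\ |y|\leq1.1L\}$. This function is negative near $\partial I$ by Step 5. Together with Step 5 and the symmetric statements we obtain
\[
 \ell_R\geq e^{-0.13L}T,\qquad m_R\geq e^{-0.13L}T'\qquad\text{for }|x|,|y|\leq1.01L .
\]
By \eqref{match} there is a unique value $\eta_R(z)$ for which $\ell_{R,\eta}/T$ and $m_{R,\eta}/T'$ exceed $e^{-0.14L}$. For all other values both quotients are at most $2\varepsilon$. So $\eta_R(z)$ is locally constant. Within distance $0.01L$ of a side of $R$ it is the value known to the heavy edge leaving $R$, and hence does not depend on $v$. By \eqref{weights} it equals the value known to the cell of $\pi(z)$ if $\pi(z)$ lies more than $2r$ outside $R$.

Let $\bar\pi(z)$ be obtained by moving $\pi(z)$ perpendicularly onto each wall of level $j$ within distance $2r$. Call $z$ \emph{liftable} if $\bar\pi(z)$ has a lift $\pi^\#(z)\in X_j^\#$ with the values $\eta_R(z)$. By Steps 2 and 5 and Lemma~\ref{lifts}, every point within $0.01L$ of a wall of level $j$ is liftable. By the same lemma the liftable points form an open and closed set, and nearby points have lifts at distance at most $5r$.

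\smallskip
\emph{Step 7: removing the other sheets.} Let $Y$ be the set of points which are not liftable. It stays away from the boundary of the star of each center. Applying (II) to $T$ and $T'$, which are at least $e^{-L}$, we remove $Y$.

Next pull $X_j^\#$ back to $\widetilde X_j$ and take an invalid component. Let $Y$ be the set of points whose lift lies in it. By Proposition~\ref{next}(2) we may assume that its vertical fresh gates are free. It then lies between two consecutive lines of fresh gates and retracts horizontally to the old line between them. So its image in $T_1$ has diameter at most $8L$. For each of its vertices apply (I), with the factors exchanged, to $\ell=\cosh d(\cdot,o)$ on the box $\{|x|\leq10L,\ |y|\leq L\}$. No point of $Y$ is near $\partial I$, and $\ell\geq1$, so this removes $Y$. All these removals require only one barrier.

\smallskip
\emph{The new atlas.} By Proposition~\ref{next}(1), $\pi^\#$ now defines a map to $X_{j+1}$. For a vertex $w$ of $X_j^\#$ put
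\[
 \Psi_w=\Big(\prod_{R\ni w}J_R(\eta_R(w))\Big)\circ\Phi_w ,
\]
where the product runs over holes of level $j$ and $\Phi_w$ is the chart at the image of $w$. Reflections of touching holes commute. So, up to negligible errors, the transitions between the $\Psi_w$ are given by \eqref{transition} with the holes of level $j$ omitted. They are translations inside an old square. By Lemma~\ref{vectors}(3), their composition along an old edge is the transition of $X_{j+1}$, up to an error negligible at level $j$. The only additional reflection applied to the reference point of $\bar\pi(z)$ is that of a hole containing $\bar\pi(z)$, and it moves this point by a bounded amount. Hence $\Psi_w(z)$ is within $3r+C$ of the new reference point. This bound and the bound $5r$ above are both less than $L_{j+1}/1000=8r$.

Averaging the $\Psi_w$ gives charts at the vertices of $X_{j+1}$, with errors negligible at level $j$. Averaging once more, with the transitions of $X_{j+1}$, changes these charts negligibly at level $j$ and makes their errors negligible at level $j+1$. This is the required atlas.

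It remains to check that the constants $C_k$ do not grow with $j$. For $k\leq1$ the charts are tame with fixed constants, because they are almost isometric and take values at distance at most $CL_j$ from $o$. The $k$-th derivatives of the new charts are bounded by $e^{CL_j}$ times the sum of those of the old charts and a fixed polynomial in their lower derivatives. Since $\sum_{i\leq j}L_i\leq2L_j$, induction on $k$ gives constants independent of $j$ and $j_0$.
\end{proof}

\end{document}
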